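\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\mi}{\mathfrak i}
\newcommand{\mC}{\mathfrak C}
\newcommand{\f}{\mathfrak f}
\newcommand{\one}{\mathbf 1}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

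\begin{document}

\title[Projective completion of family Floer mirrors]{Projective completion of family Floer mirrors\\ for maximal Calabi--Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a polarized maximal degeneration of compact Calabi--Yau manifolds, we prove that family Floer theory produces a projective mirror. The smooth fiber has a Lagrangian torus fibration near the one-dimensional strata of a minimal model. We show that the quantum-corrected dual of this fibration is an open analytic subspace of a normal projective variety with trivial canonical sheaf over the Novikov field, and that all its meromorphic functions are rational. The embedding is given by theta functions that count Maslov-2 disks in the total space of the degeneration. We need no singular Lagrangian fibers, no Lagrangian section and no ambient toric variety.
\end{abstract}

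\maketitle
\tableofcontents

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, the mirror of a Calabi--Yau manifold near a maximal degeneration is obtained in three steps. One finds a Lagrangian torus fibration, dualizes its smooth part with corrections from holomorphic disks, and compactifies the result. Fukaya \cite{FuFamily} and Kontsevich--Soibelman \cite{KS} placed the second step in non-archimedean geometry. After work of Tu \cite{Tu} and Abouzaid \cite{Ab}, it was carried out by Yuan \cite{Y}: a semipositive Lagrangian fibration $\pi_0:X_0\to B_0$ with vanishing obstruction ideals determines an analytic space $X_0^\vee$ over the Novikov field.

The space $X_0^\vee$ is glued from infinite series of disk counts, and nothing in its construction makes it algebraic. It has been embedded in algebraic varieties in examples where the wall crossings can be computed \cite{Ylocal,YAn,YY}. For a compact Calabi--Yau manifold, the route suggested in \cite[\S1.2]{Y} is to start from a global fibration and supply the duals of its singular fibers. In general, however, fibrations have been constructed only on open subsets \cite{BP,BL,Li}.

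In this paper we carry out the compactification for every polarized maximal degeneration. The main point is that singular fibers are unnecessary. The tori over a neighborhood of one graph already determine a projective mirror.

\subsection{Main theorem}
Let $\Lambda=\C((T^\R))$ be the Novikov field, with valuation ring $\Lambda_0$, maximal ideal $\Lambda_+$ and norm $|\cdot|=e^{-\val}$. Analytic spaces are taken in the sense of Berkovich.

A \emph{polarized maximal degeneration} is a smooth projective family over a punctured complex algebraic curve, with a relatively ample line bundle $H$, subject to two conditions. The fibers are connected $n$-folds, $n\ge2$, with trivial canonical bundle, and the monodromy on $H^n$ around the puncture has a Jordan block of size $n+1$. By Moser's theorem, the fibers with K\"ahler forms in $c_1(H)$ are all symplectomorphic to one manifold $(X,\omega)$.

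For a simplicial complex $\Sigma$ with vertex set $I$, the \emph{Stanley--Reisner ring} $\C[\Sigma]$ is the quotient of $\C[u_i:i\in I]$ by the monomials whose support is not a face. We put $\PP_\Sigma=\Proj\C[\Sigma]$.

\begin{thm}\label{main}
Let $(X,\omega)$ be the fiber of a polarized maximal degeneration. There are a triangulation $\Sigma$ of the essential skeleton, and a smooth proper Lagrangian torus fibration $\pi_0:X_0\to B_0$ on an open subset of $X$, whose base is connected and contains the dual graph of $\Sigma$. The fibers are graded and have vanishing obstruction ideals, so the family Floer mirror $\pi_0^\vee:X_0^\vee\to B_0$ is defined. Counts of Maslov-2 disks in the total space of the degeneration define a line bundle $\cL$ on $X_0^\vee$ with sections $\theta_i$, $i\in I$. Put
\[
R=\bigoplus_{k\ge0}H^0(X_0^\vee,\cL^k),\qquad X^\vee=\Proj R .
\]
Then the following hold.
\begin{itemize}
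\item[i)] The monomials in the $\theta_i$ supported on faces of $\Sigma$ form a $\Lambda$-basis of $R$. Their $\Lambda_0$-span is a subring whose reduction modulo $\Lambda_+$ is $\C[\Sigma]$.
\item[ii)] $X^\vee$ is an irreducible normal projective variety of dimension $n$. It is Gorenstein and log canonical, its canonical sheaf is trivial, and $h^p(X^\vee,\cO)=b_p(\Sigma)$ for all $p$.
\item[iii)] The $\theta_i$ define an open immersion $X_0^\vee\hookrightarrow(X^\vee)^\an$. Its image contains every point that specializes outside the codimension-two strata of $\PP_\Sigma$.
\item[iv)] Every meromorphic function on $X_0^\vee$ is the restriction of a rational function on $X^\vee$.
\end{itemize}
\end{thm}

The proof applies to every K\"ahler class, rational or not, on an adapted model in the sense of Definition \ref{adapted}. Its Floer-theoretic foundations are those of \cite{Y}, namely the Kuranishi theory of Fukaya--Oh--Ohta--Ono with the divisor axiom. The statements we use are listed in \S\ref{review}.

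Projective mirror candidates have been constructed by other methods. Gross--Siebert \cite{GS} use punctured Gromov--Witten invariants. Keel--White--Yu \cite{KWY} use non-archimedean disks, and prove statements similar to i) and ii) for their algebra. On the symplectic side, Bai--Haney \cite{BH} follow a proposal of Perutz and Siebert and use the fixed point Floer cohomology of the monodromy. They assume that the resulting ring is commutative and that a Lagrangian section exists, verify this for classes of toric degenerations, and obtain an embedding of categories. These constructions do not start from the Floer-theoretic dual of a torus fibration. To our knowledge, Theorem \ref{main} is the first algebraicity theorem for that dual which holds for general compact Calabi--Yau manifolds.

We do not claim that the fibers of $\pi_0$ are special, or that $X^\vee$ is smooth or independent of the minimal model. We also do not identify $X^\vee$ with the varieties above, or prove homological mirror symmetry for it.

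\subsection{Application}\leavevmode

\textbf{\textit{Mirror volume form.}} The existence of a volume form on the family Floer mirror is left open in \cite[\S1.2]{Y}, where it is raised for K3 surfaces. For our fibration it exists in all dimensions.

\begin{cor}\label{volume}
There is an analytic $n$-form on $X_0^\vee$ which in every Floer-theoretic chart equals
$c\,(1+g)\,d\log Y_1\wedge\dots\wedge d\log Y_n$, where $c\in\Lambda$, $|c|=1$, and $|g|<1$ on the chart.
\end{cor}

\textbf{\textit{Algebraicity of disk counts.}} Any $n+2$ of the series $\theta_i$ satisfy a nonzero homogeneous polynomial equation over $\Lambda$, and the same equation holds for all the tori. For example, if $\Sigma$ is the boundary of an $(n+1)$-simplex, then by i) the mirror is a hypersurface
\[
\theta_0\theta_1\cdots\theta_{n+1}=\sum_m c_m\theta^m,\qquad c_m\in\Lambda_+,
\]
of degree $n+2$ in $\PP^{n+1}$.

\textbf{\textit{A birational invariant of the fibration.}} By \cite[Theorem 1.1]{Y}, the space $X_0^\vee$ depends only on $(X,\omega,\pi_0)$. By iv), so does the birational class of $X^\vee$.

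\subsection{Outline}
Near the one-dimensional strata, the total space $\cX$ of the degeneration looks toric. In \S\ref{fibration} we use this to construct tori $L_q\subset X$ that are preserved by the monodromy. Each $L_q$ sweeps out a Lagrangian $(n+1)$-torus $\LL_q\subset\cX$. The base $B_0$ is a neighborhood of a balanced graph $\Gamma$. Fibrations on this region were constructed by Fern\'andez de Bobadilla--Pe{\l}ka \cite{BP}, and their non-archimedean analogue by Nicaise--Xu--Yu \cite{NXY}. We give a direct construction because we need a symplectic form on all of $\cX$.

In \S\ref{floer} we sort the disks on $\LL_q$ by their intersections with the central fiber. Disks over the small base disk that miss the central fiber lie in smooth fibers, and they give the quantum corrections of $X_0^\vee$. Disks that meet one component $D_i$ once define $\theta_i$. The interpretation of theta functions as Maslov-2 counts comes from \cite{Au,GHK}, and the idea that monodromy is mirror to a line bundle is due to Kontsevich. One $A_\infty$ relation between the two kinds of disks forces the obstruction to vanish. This relation is a leading term of the master equation discussed in \cite{Au2}.

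In \S\ref{mirror} we use only the leading terms of the $\theta_i$. Over each edge of $\Gamma$ the mirror is a product of an annulus and an affinoid torus, whatever the corrections are. The maximum principle then shows that every section of $\cL^k$ of norm one reduces to an element of $\C[\Sigma]$. This bounds $R$ from above, and the theta functions attain the bound.

\section{Lagrangian fibration along the one-dimensional strata}\label{fibration}

\subsection{Adapted models}
In an $n$-dimensional simplicial complex, a \emph{facet} is a face with $n+1$ vertices and a \emph{ridge} is a face with $n$ vertices.

\begin{defn}\label{adapted}
An \emph{adapted model} is a morphism $f:\cX\to S$ from a smooth projective $(n+1)$-fold to a smooth projective curve, which over a punctured neighborhood of $0\in S$ is a finite base change of the given family. It comes with components $D_i$ ($i\in I$) of $f^{-1}(0)$ of multiplicity one and a simplicial complex $\Sigma$ on $I$, such that:
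\begin{itemize}
\item[(M1)] $\Sigma$ is a closed connected orientable rational homology $n$-manifold.
\item[(M2)] There are a point $p_\sigma$ for each facet $\sigma$ and a curve $Z_\tau\cong\PP^1$ for each ridge $\tau$. In a neighborhood of $Z=\bigcup Z_\tau$, the fiber $f^{-1}(0)$ is the simple normal crossing divisor $\sum D_i$, and its strata of dimension zero and one are $p_\sigma=\bigcap_{i\in\sigma}D_i$ and $Z_\tau=\bigcap_{i\in\tau}D_i$.
\item[(M3)] There is a rational $(n+1)$-form $\Omega$ with simple poles along the $D_i$ and with no zeros or poles over a punctured neighborhood of $0$.
\end{itemize}
\end{defn}

\begin{prop}\label{models}
Every polarized maximal degeneration has an adapted model with a K\"ahler class restricting to $c_1(H)$, in which $\Sigma$ triangulates the essential skeleton.
\end{prop}

This follows from the minimal model program; see \S\ref{appmodels}. Fix an adapted model, with complex structure $J$ and any K\"ahler form $\omega$. Fix a rational function $t$ on $S$ that is a local coordinate at $0$, and write $t$ also for $t\circ f$. Each ridge $\tau$ lies in exactly two facets, which we always write as
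\[
\sigma=\tau\cup\{a\},\qquad \sigma'=\tau\cup\{a'\}.
\]

\subsection{Toric charts}

\begin{lem}\label{charts}
A neighborhood $N$ of $Z$ is covered by smooth charts $(z_i)_{i\in\sigma}:U_\sigma\to\C^\sigma$, one for each facet, whose images are unions of polydisks centered at $0$. They have the following properties.
\begin{itemize}
\item[(a)] $t=\prod_{i\in\sigma}z_i$, and $z_i$ is a local equation of $D_i$ up to a smooth unit.
\item[(b)] The chart is holomorphic near $p_\sigma$, and its differential is complex linear at the points of $Z$.
\item[(c)] Two charts $z,z'$ overlap only if their facets share a ridge $\tau$, and then
\begin{equation}\label{monomial}
z'_{a'}=c_az_a^{-1},\qquad z_i'=c_iz_iz_a^{b_i}\quad(i\in\tau),
\end{equation}
with constants $c_a,c_i\in\C^*$ and integers $b_i$ such that $\sum_{i\in\tau}b_i=2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Z_\sigma$ be the union of the curves $Z_\tau\setminus\{p_{\sigma'}\}$ over the ridges $\tau\subset\sigma$. It is isomorphic to the union of the coordinate axes in $\C^\sigma$. For $i\in\sigma$, choose an algebraic trivialization of $\cO(D_i)|_{Z_\sigma}$ and extend it holomorphically to a Stein neighborhood of $Z_\sigma$, which exists by \cite{Siu}. Dividing the canonical section by it gives a local equation $z_i$ of $D_i$. The unit $t/\prod z_i$ is algebraic on $Z_\sigma$, hence constant there, and we absorb it into one of the $z_i$. The function $z_a$ is an affine coordinate on $Z_\tau\setminus\{p_{\sigma'}\}$. So $z$ is a holomorphic chart near any compact subset of $Z_\sigma$.

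The algebraic units on $Z_\tau\setminus\{p_\sigma,p_{\sigma'}\}\cong\C^*$ are monomials. Near this curve, \eqref{monomial} therefore holds with the right sides multiplied by $e^{h_a}$ and $e^{h_i}$, for holomorphic functions $h_a,h_i$ that vanish on $Z_\tau$. Comparing the two expressions for $t$ gives $\sum b_i=2$ and $h_a+\sum h_i=0$.

For each ridge, order its two facets and multiply $z'_{a'}$ and $z_i'$ by $e^{-\chi h_a}$ and $e^{-\chi h_i}$. Here $\chi$ is a cutoff function equal to $1$ for $|z_a|\le3$ and to $0$ for $|z_a|\ge4$. The product of the coordinates is unchanged. Since the $h$'s vanish on $Z_\tau$, the differential along $Z$ stays complex linear and invertible. Finally, restrict to thin unions of polydisks, using $z$ where $|z_a|<2$ and $z'$ where $|z_a|>1$.
\end{proof}

The torus $(S^1)^\sigma$ acts on $U_\sigma$. On overlaps these actions agree up to an isomorphism of tori. So orbits, invariant forms and averaging make sense on $N$.

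\begin{lem}\label{form}
There is a symplectic form on $\cX$ that is cohomologous to $\omega$, tames $J$, and is invariant near $Z$.
\end{lem}

\begin{proof}
We use a standard gluing fact. If $K\subset\cX$ is a closed analytic subset and $\omega+dd^c\varphi$ is positive at the points of $K$, then it agrees near $K$ with a K\"ahler form in the class $[\omega]$. Indeed, let $\psi$ be quasi-plurisubharmonic, smooth off $K$, with logarithmic poles along $K$ \cite[Lemma 2.1]{DP}. For $\delta$ small and $A$ large, use as potential the regularized maximum of $\varphi$ and $\delta\psi+A$ near $K$, and $\delta\psi+A$ elsewhere.

\emph{Step one.} Applying this to the points $p_\sigma$, we may assume that $\omega$ is the standard form in the chart $z$ near each $p_\sigma$.

\emph{Step two.} We make each $\omega|_{Z_\tau}$ rotation invariant. Write its average as $\omega|_{Z_\tau}+dd^c\varphi_\tau$. The function $\varphi_\tau$ is harmonic near the two poles. Its own average is harmonic on $Z_\tau$, hence constant, so we can normalize $\varphi_\tau$ to vanish at both poles. Extend the $\varphi_\tau$ to a smooth function $\varphi$ that near $p_\sigma$ equals the pluriharmonic function $\sum_{a\in\sigma}\varphi_{\sigma\setminus a}(z_a)$. Then $\omega+dd^c\varphi$ is positive near the $p_\sigma$ and on each $TZ_\tau$.

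Write $z_\tau=(z_i)_{i\in\tau}$, extended along the open curve by \eqref{monomial}. Near $Z_\tau$, add to $\varphi$ a large multiple of $\chi(z_a)|z_\tau|^2$, where $\chi\ge0$ vanishes exactly on small disks around the poles. The form becomes positive at all points of $Z$, and we apply the gluing fact with $K=Z$.

\emph{Step three.} Let $\omega_0$ be the average of $\omega$ on $N$. It is closed, and it tames $J$ near $Z$ by Lemma \ref{charts}(b). The difference $\omega_0-\omega$ vanishes near the $p_\sigma$ and pulls back to zero on each $Z_\tau$. On a tube around $Z_\tau$, the radial homotopy in $z_\tau$ gives a primitive $\lambda$ of $\omega_0-\omega$ that is $O(|z_\tau|)$ and vanishes near the poles. Let $\kappa:[0,\infty)\to[0,1]$ equal $1$ near $0$, vanish on $[\delta,\infty)$, and satisfy $|x\kappa'(x)|\le\delta$. Then
\[
\omega+d\big(\kappa(|z_\tau|)\lambda\big)=(1-\kappa)\omega+\kappa\omega_0+O(\delta).
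\]
This form tames $J$ for small $\delta$ and equals $\omega_0$ near $Z$.
\end{proof}

From now on $\omega$ denotes this form, and we shrink the $U_\sigma$ so that it is invariant on $N$. Its restriction to an orbit is invariant and exact, hence zero.

\subsection{Integral affine structure}\label{affine}
A free orbit in $U_\sigma$ bounds the coordinate disks $\beta_i$, $i\in\sigma$. Put $\gamma_i=\partial\beta_i$, and let $E_i$ be the area of $\beta_i$. The $E_i$ are the components of the moment map. By \eqref{monomial} we have $\gamma_{a'}=-\gamma_a+\sum b_i\gamma_i$, and hence
\begin{equation}\label{areas}
E_a+E_{a'}=\ell_\tau+\sum_{i\in\tau}b_iE_i,\qquad \ell_\tau=\int_{Z_\tau}\omega>0 .
\end{equation}
By the local normal form of moment maps, the orbit space near $Z_\tau$ is a neighborhood of the compact edge of the polyhedron $\{E_a,E_{a'},E_i\ge0\}$.

Let $r>0$ be small and put $X=\{t=r\}$, the fiber near $0$. By Moser's theorem, $(X,\omega|_X)$ is symplectomorphic to the fiber with its original K\"ahler form. The orbits in $N\cap\{|t|=r\}$ are Lagrangian tori $\LL_q\subset\cX$, parametrized by an $n$-manifold $B$. The tori
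\[
L_q=\LL_q\cap X
\]
form a Lagrangian fibration $N\cap X\to B$. Its action coordinates are the differences $E_i-E_j$, and $H_1(L_q)\subset H_1(\LL_q)$ is spanned by the $\gamma_i-\gamma_j$.

For each ridge $\tau$ and each $s\in[0,\ell_\tau]$, there is a unique point of $B$ with
\begin{equation}\label{edge}
E_i=\epsilon\quad(i\in\tau),\qquad E_a=s+\epsilon,\qquad E_{a'}=\ell_\tau-s+\epsilon
\end{equation}
for some small $\epsilon>0$. The last equation follows from the others by \eqref{areas}. To see existence and uniqueness, note that the action coordinates are local coordinates on every level set of $|t|$ in the orbit space. So $|t|$ increases from $0$ with positive derivative as $\epsilon$ increases with $s$ fixed. By compactness, $\epsilon\to0$ uniformly in $s$ as $r\to0$.

The points \eqref{edge} form a straight segment $\Gamma_\tau\subset B$ of affine length $\ell_\tau$. Its endpoints are $q_\sigma$ and $q_{\sigma'}$, where $q_\sigma$ is the point at which all $E_i$, $i\in\sigma$, are equal. Thus $\Gamma=\bigcup\Gamma_\tau$ is the dual graph of $\Sigma$, and it is connected by (M1). At each vertex the $n+1$ primitive edge directions span the tangent space and sum to zero. Our base $B_0$ will be a small connected open neighborhood of $\Gamma$.

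Near $p_\sigma$, the form $\Omega$ is a unit times $\bigwedge d\log z_i$. So its phase on $\LL_{q_\sigma}$ is null-homotopic, and so is the phase of the volume form $\Omega/dt$ on $L_{q_\sigma}$. By connectedness the same holds for all $q\in B_0$. In particular the $L_q$ are graded, all disks on them have Maslov index zero, and the semipositivity assumption \cite[Assumption 1.2]{Y} holds. We give all tori the spin structures of their invariant framings.

\section{$A_\infty$ structures in the total space}\label{floer}

\subsection{Review}\label{review}
We write $E(\beta)$ for the area and $\mu(\beta)$ for the Maslov index. We use the following results, which are collected or proved in \cite{Y} on the basis of \cite{FOOO,FOOOK,FOOOD,FuCyclic}.

(F1) Let $K$ be a closed spin Lagrangian in a closed symplectic manifold, and let $(J_s)_{s\in P}$ be tame almost complex structures, where $P$ is a point or $[0,1]$. A choice of virtual data gives a gapped $A_\infty$ deformation $\check\m_{k,\beta}$ of the de Rham algebra $\Omega^*(P\times K)$, with $\deg\check\m_{k,\beta}=2-k-\mu(\beta)$. It has unit $\one$ and satisfies the divisor axiom. In particular, for closed one-forms $b$ and $\beta\ne0$,
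\[
\check\m_{k,\beta}(b,\dots,b)=\tfrac1{k!}\langle\partial\beta,b\rangle^k\,\check\m_{0,\beta}.
\]
For $P=[0,1]$ it is called a pseudo-isotopy, and its restrictions to the endpoints can be prescribed \cite[\S2.5]{Y}.

(F2) A strong contraction of $\Omega^*(K)$ onto $H^*(K)$ that preserves $\one$ gives a minimal model $\m$ and a unital homotopy equivalence $\mi:\m\to\check\m$. The minimal model is unital and satisfies the divisor axiom. A pseudo-isotopy gives a unital homotopy equivalence $\check\mC$ between its endpoints. Both constructions are explicit sums over trees \cite[\S\S2.3--2.4]{Y}.

(F3) The boundary length of a holomorphic disk is at most a constant times its area. The constant is uniform for nearby Lagrangians and nearby almost complex structures \cite[Lemma 4.1]{Y}.

(F4) Suppose that the fibers $L_q$ are graded and that $\sum_\beta T^{E(\beta)}Y^{\partial\beta}\m_{0,\beta}=0$ in their harmonic minimal models. Then the affinoid torus fibration $\pi_0^\vee:X_0^\vee\to B_0$ exists and is independent of choices \cite[Theorem 1.1 and \S4]{Y}. For a small rational polyhedron $\Delta$ and $q\in\Delta$, the part over $\Delta$ has a chart $\Sp\Lambda\langle\Delta;q\rangle$. This algebra consists of the series $\sum_{\alpha\in H_1(L_q)}c_\alpha Y^\alpha$ with $\val(c_\alpha)+\langle\alpha,x-q\rangle\to\infty$ for all $x\in\Delta$.

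For $q,q'\in\Delta$, take a small diffeomorphism $F$ with $F(L_q)=L_{q'}$. Take a pseudo-isotopy from the algebra of $(L_{q'},J)$ to the pushforward by $F$ of the algebra of $(L_q,J)$; this is Fukaya's trick. Let $\mi'$ and $\mi^F$ be the maps from the minimal models of these two algebras. There is a homomorphism $\mC$ of minimal models such that $\mi^F\circ\mC$ is homotopic to $\check\mC\circ\mi'$ \cite[Lemma 3.10]{Y}. The transition map $\psi$ from the chart at $q'$ to the chart at $q$ satisfies
\begin{align}
\psi^*Y^\alpha&=T^{\langle\alpha,q'-q\rangle}\,Y^\alpha\exp\langle\alpha,g\rangle,\qquad \|g\|<1,\label{small}\\
\psi(e^b)&=T^{q'-q}\,e^{\mC_*b},\qquad b\in H^1(L_{q'};\Lambda_+).\label{transition}
\end{align}
Here $\|\cdot\|$ is the supremum norm, and $\f_*b=\sum T^{E(\beta)}\f_{k,\beta}(b,\dots,b)$ for a homomorphism $\f$.

\subsection{Disk classes}
The tori $\LL_q$ need not be semipositive, since the central fiber may contain spheres of negative Chern number. We will use only a part of their $A_\infty$ structure.

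Let $\cJ$ be the set of tame almost complex structures on $\cX$ close to $J$ for which $f$ is holomorphic. In the coordinate $W=(J'+J)^{-1}(J'-J)$, this condition is the linear equation $df\circ W=0$. So $J$ is joined to nearby elements of $\cJ$ by short paths in $\cJ$. For Fukaya's trick we use diffeomorphisms
\[
F(z)_j=e^{\chi(z)v_j}z_j,\qquad v_j\in\R,\quad \textstyle\sum_j v_j=0,
\]
where $\chi$ is a cutoff function equal to $1$ near $\LL_q$. They take $\LL_q$ to any nearby $\LL_{q'}$ and satisfy $f\circ F=f$, so $F_*J\in\cJ$. In (F4) we use the restrictions to $X$ of these diffeomorphisms and paths.

Call a class in $H_2(\cX,\LL_q)$ \emph{effective} if it is a sum of classes of stable disks, each holomorphic for some element of $\cJ$. Only effective classes occur in (F1) and (F2). Fix a fiber $X_\infty$ of $f$ outside the disk $\{|t|\le r\}$. A class has \emph{type $0$} if its intersection numbers with $X_\infty$ and with all components of $f^{-1}(0)$ vanish. It has \emph{type $i$}, for $i\in I$, if the same holds except that $\beta\cdot D_i=1$.

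\begin{lem}\label{types}
A holomorphic stable disk of type $0$ lies in one fiber of $f$. If a class of type $0$ is a sum of effective classes, they all have type $0$. If a class of type $i$ is such a sum, then one summand has type $i$ and the others have type $0$. Effective classes of type $0$ and type $i$ have Maslov index $0$ and $2$, and $t$ has winding number $0$ and $1$ on their boundaries.
\end{lem}

\begin{proof}
For a holomorphic stable disk $u$, the numbers $[u]\cdot f^{-1}(0)$ and $[u]\cdot X_\infty$ are the degrees of the holomorphic map $f\circ u$ on the two sides of the circle $|t|=r$. They are nonnegative, and their difference is the winding number. If both vanish, then $f\circ u$ is constant and $u$ has type $0$. As $D_i$ has multiplicity one, the statements about sums follow.

If $[u]\cdot X_\infty=0$, then $u$ lies over $\{|t|\le r\}$. The phase of $\Omega$ on $\LL_q$ is null-homotopic, so $\mu([u])=-2[u]\cdot\operatorname{div}\Omega$ as in \cite[Lemma 3.1]{Au}. Now use (M3).
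\end{proof}

Thus the $A_\infty$ relations in classes of type $0$ or $i$ involve only operations of these types.

Choose compact invariant sets $K_\sigma\subset U_\sigma$ whose interiors cover $Z$. By the monotonicity lemma there is $\hbar>0$, independent of $r$, such that for all $J'\in\cJ$ every $J'$-holomorphic stable disk of area less than $\hbar$ with boundary in $K_\sigma$ lies in $U_\sigma$.

\begin{lem}\label{lowenergy}
Suppose $\LL_q\subset K_\sigma$, and let $\beta$ be effective with $E(\beta)<\hbar$. If $\beta$ has type $0$, then $\beta=0$. If $\beta$ has type $j$, then $j\in\sigma$ and $\beta=\beta_j$.
\end{lem}

\begin{proof}
The class comes from $H_2(U_\sigma,\LL_q)$. This group has basis $(\beta_i)_{i\in\sigma}$, and $\beta_i\cdot D_j=\delta_{ij}$.
\end{proof}

Take $r$ so small that $\epsilon<\hbar$ in \eqref{edge}, and that each $\LL_q$ with $q\in\Gamma_\tau$ lies in the interior of some $K_\sigma$ with $\sigma\supset\tau$. We take $B_0=\bigcup B_\tau$, where $B_\tau$ is a connected open neighborhood of $\Gamma_\tau$ on which the last condition persists and $E_j<\hbar$ for all $j\in\tau$. By monotonicity, we may also assume that $J$-holomorphic stable disks of area $\epsilon$ on $\LL_{q_\sigma}$ stay in the ball around $p_\sigma$ where $J$ and $\omega$ are standard.

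\subsection{Restriction to the fiber}
Let $\rho$ denote the restriction of forms and cohomology classes from $\LL_q$ to $L_q$.

\begin{lem}\label{restriction}
For a family $(J_s)_{s\in P}$ in $\cJ$, the virtual data for $\LL_q\subset\cX$ can be chosen to induce virtual data for $L_q\subset X$, in such a way that for every class $\beta$ of type $0$
\begin{equation}\label{rho}
\rho\circ\check\m^{\LL_q}_{k,\beta}=\sum_{\beta'\mapsto\beta}\check\m^{L_q}_{k,\beta'}\circ\rho^{\otimes k}.
\end{equation}
The sum is over classes $\beta'\in H_2(X,L_q)$. For $P=[0,1]$, such data at the endpoints can be extended.
\end{lem}

\begin{proof}
A Kuranishi chart consists of the maps $u$ near a given stable map with $\bar\partial u\in\mathcal E(u)$. The obstruction space $\mathcal E(u)$ is a sum of finite-dimensional spaces. These are chosen at reference maps, separately for each disk component with its sphere bubbles, and moved to $u$ by parallel transport \cite{FOOOD}, \cite[\S3]{FuCyclic}. They must be large enough to make the linearized equation surjective and $\mathrm{ev}_0$ submersive.

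By Lemma \ref{types}, only reference maps of type $0$ enter the charts for a class of type $0$, and these lie in fibers of $f$. At such a map the linearized operator preserves $\ker df$. The quotient is the $\bar\partial$-operator on the trivial line bundle with boundary condition $\R$, which is onto and has the real constants as kernel. So spaces of forms with values in $\ker df$ are large enough. We choose such spaces and transport them by a connection that preserves $\ker df$. Extending the data over $[0,1]$ only adds reference maps, at which we make the same kind of choice.

Now every $u$ in a chart of type $0$ satisfies $\bar\partial(f\circ u)=0$. Since $f\circ u$ has degree zero, it is constant. Hence all the maps $f\circ\mathrm{ev}_j$ agree on the whole chart. The submanifold $\mathrm{ev}_0^{-1}(P\times L_q)$ consists of maps into $X$, and it is the Kuranishi chart for $L_q\subset X$ defined by the same obstruction spaces. Passing to this submanifold commutes with coordinate changes, boundary fiber products and forgetful maps. It respects the relative orientation of $\mathrm{ev}_0$, because the spin structure on $T\LL_q|_{L_q}=TL_q\oplus\R$ is the stabilized one.

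A CF-perturbation for which $\mathrm{ev}_0$ is strongly submersive restricts to one with the same property. Equation \eqref{rho} is then base change for integration along the fibers of $\mathrm{ev}_0$. This proves it below any energy cut. The cuts are removed by integrating pseudo-isotopies, and this commutes with $\rho$.
\end{proof}

We also choose compatible contractions. On $S^1=\R/\Z$, let $\iota$ be the inclusion of constant forms, and set
\[
p(\phi+\eta\,dx)=\phi(0)+\bar\eta\,dx,\qquad h(\phi+\eta\,dx)=-\int_0^x(\eta-\bar\eta),\qquad \bar\eta=\int_0^1\eta .
\]
This is a strong contraction. Identify $\LL_q$ with $L_q\times S^1$ using one of the circles $\gamma_i$. If $(i,\pi,G)$ is the harmonic contraction of $L_q$, then
\[
(i\otimes\iota,\ \ \pi\otimes p,\ \ G\otimes1+i\pi\otimes h),
\]
with Koszul signs, is a strong contraction for $\LL_q$. Since the values of $h$ vanish at $x=0$, the map $\rho$ intertwines it with $(i,\pi,G)$. The tree formulas in (F2) now show that \eqref{rho} also holds for the minimal models $\m$, for the maps $\mi$, and for the maps $\check\mC$.

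\subsection{Obstruction ideal}
In this subsection $\m$ is the minimal model of $\LL_q$. For $\beta$ of type $i$, the class $\m_{0,\beta}$ has degree zero, and we write $\m_{0,\beta}=n_\beta\one$.

\begin{lem}\label{basic}
For $q\in B_\tau$ and $j\in\tau$, we have $n_{\beta_j}=\pm1$.
\end{lem}

\begin{proof}
By Lemmas \ref{types} and \ref{lowenergy}, $\beta_j$ is not a sum of two nonzero effective classes. So for any family in $\cJ$, the $A_\infty$ relation in this class reads $d\check\m_{0,\beta_j}=0$, and $\check\m_{0,\beta_j}$ is a constant function on $P\times\LL_q$. This constant is $n_{\beta_j}$. It is therefore independent of the virtual data and, by Fukaya's trick, locally constant in $q$. At $q=q_\sigma$ the moduli space consists of the coordinate disks on a product torus in $\C^{n+1}$. They are regular, and exactly one passes through each point of the torus.
\end{proof}

\begin{prop}\label{unobstructed}
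For $q\in B_0$ and every $\beta$ of type $0$, we have $\m_{0,\beta}=0$. Consequently the obstruction ideal of $L_q$ vanishes.
\end{prop}

\begin{proof}
Let $q\in B_\tau$ and $j\in\tau$. Consider the $A_\infty$ relation with two inputs in the class $\beta_j$. This class does not split, $\m_{1,0}=0$, and $\m_{0,\beta_j}$ is a multiple of the unit. So the relation is the Leibniz rule for $\m_{1,\beta_j}$ with respect to the cup product. By the divisor axiom and Lemma \ref{basic}, $\m_{1,\beta_j}$ is $\pm\langle\gamma_j,\cdot\rangle$ on $H^1(\LL_q)$. Hence on $H^2(\LL_q)=\bigwedge^2H^1(\LL_q)$ it is, up to sign, the contraction $\iota_{\gamma_j}$.

Suppose $\beta$ has type $0$ and $\m_{0,\beta}\neq0$, with $E(\beta)$ as small as possible. The relation with no inputs in the class $\beta+\beta_j$ is
\[
\sum_{\beta'+\beta''=\beta+\beta_j}\m_{1,\beta'}(\m_{0,\beta''})=0 .
\]
If $\beta''$ has type $j$, the term vanishes by unitality. Otherwise $\beta'$ has type $j$ and $\beta''$ has type $0$. If $\beta'\neq\beta_j$, then $E(\beta')\ge\hbar>E_j$, so $E(\beta'')<E(\beta)$ and the term vanishes again. Thus $\iota_{\gamma_j}\m_{0,\beta}=0$ for all $j\in\tau$. A two-form on an $(n+1)$-dimensional space that is annihilated by $n$ independent vectors is zero. This is a contradiction.

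The last assertion follows from \eqref{rho} for minimal models, because the map $H_2(X,L_q)\to H_2(\cX,\LL_q)$ preserves areas and $H_1(L_q)\to H_1(\LL_q)$ is injective.
\end{proof}

Hence (F4) applies, and $X_0^\vee$ is defined. Earlier criteria for unobstructedness, under other hypotheses, are in \cite{So,STV,Yunobs}.

\subsection{Potentials}
Let $A$ be one of the $A_\infty$ algebras on $H^*(\LL_q)$, $\Omega^*(\LL_q)$ or $\Omega^*([0,1]\times\LL_q)$, and write $\m$ for its operations. A \emph{Maurer--Cartan element} is an element $b\in A^1\hat\otimes\Lambda_+$ with
\[
\sum_{\beta\text{ of type }0}\ \sum_kT^{E(\beta)}\m_{k,\beta}(b,\dots,b)=0 .
\]
Two such elements are gauge equivalent, $b_0\sim b_1$, if they are the endpoint values of a Maurer--Cartan element of the trivial pseudo-isotopy. By \cite[\S4.3]{FOOO}, a homotopy equivalence $\f$ induces a bijection $\f_*$ on gauge classes, which depends only on the homotopy class of $\f$. We apply this to the type $0$ parts, and to the algebras of $L_q$.

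In our minimal models, every element of $H^1\otimes\Lambda_+$ is a Maurer--Cartan element, by Proposition \ref{unobstructed} and the divisor axiom. Gauge equivalence there is equality. Indeed, the $ds$-component of the equation for $b(s)+ds\cdot c(s)\one$ is $\frac{d}{ds}b=0$, by unitality.

\begin{lem}\label{potential}
For a Maurer--Cartan element $b$ and $i\in I$, there is $w_i(b)\in\Lambda_0$ with
\[
\sum_{\beta\text{ of type }i}\ \sum_kT^{E(\beta)}\m_{k,\beta}(b,\dots,b)=w_i(b)\,\one .
\]
The number $w_i(b)$ is invariant under gauge equivalence and under unital homomorphisms.
\end{lem}

\begin{proof}
The left side $w$ has degree zero. By the $A_\infty$ relations of type $i$ and the Maurer--Cartan equation, it is killed by the $b$-deformed type $0$ differential. This differential is $\m_{1,0}$ modulo $\Lambda_+$ and kills $\one$. Subtract from $w$ its value at one point. The leading coefficient of a nonzero remainder would be a constant function that vanishes at that point. So $w$ is constant. Applying this on $[0,1]\times\LL_q$ gives gauge invariance.

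Now insert $b$ in all inputs of the type $i$ relations for a homomorphism $\f$. For $\beta$ of type $i$, the element $\f_{k,\beta}(b,\dots,b)$ has degree $-1$ and vanishes. So one side is $w_i(\f_*b)\one$. By the Maurer--Cartan equation and unitality, the other side is $w_i(b)\one$.
\end{proof}

\section{Mirror construction}\label{mirror}

\subsection{Theta functions}
For $q\in B_0$ and $i\in I$, define
\[
\theta_i^q=\sum_{\beta\text{ of type }i}n_\beta\,T^{E(\beta)}\,Y^{\partial\beta}.
\]
Choose $\gamma\in H_1(\LL_q)$ of winding number one. By Lemma \ref{types}, the exponents of $Y^{-\gamma}\theta_i^q$ lie in $H_1(L_q)$. By (F3), this series belongs to $\Lambda\langle\Delta;q\rangle$ for small $\Delta$. Another choice of $\gamma$ multiplies all these series by the same monomial, so we omit $Y^{-\gamma}$ from the notation.

Lemmas \ref{lowenergy} and \ref{basic} give the leading terms. For $q\in B_\tau$ and $j\in\tau$,
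\begin{equation}\label{lead}
\theta_j^q=\pm T^{E_j(q)}Y^{\gamma_j}+\text{terms of larger area}.
\end{equation}
In particular $\theta_j^q$ has no zeros near the fiber over $q$. For $q\in\Gamma$, call $j$ \emph{dominant} if $q=q_\sigma$ and $j\in\sigma$, or if $q$ is interior to $\Gamma_\tau$ and $j\in\tau$. By \eqref{edge} and Lemma \ref{lowenergy},
\begin{equation}\label{dominant}
E_j(q)=\epsilon\ \text{ if $j$ is dominant};\qquad\text{otherwise all terms of $\theta_j^q$ have area}>\epsilon .
\end{equation}

\begin{prop}[Wall crossing]\label{wall}
The maps $[\theta_i^q]_{i\in I}$ glue to a morphism $\Theta:X_0^\vee\to(\PP_\Lambda^{|I|-1})^\an$.
\end{prop}

\begin{proof}
Take $q,q',F$ as in (F4). The flux of $F$ is a class $v\in H^1(\LL_q;\R)$ with $E(F_*\beta)=E(\beta)+\langle\partial\beta,v\rangle$ and $\rho v=q'-q$. We use the notation of (F4) for both $\LL_{q'}$ and $L_{q'}$.

Let $b'\in H^1(L_{q'};\Lambda_+)$, and lift it to $\hat b'\in H^1(\LL_{q'};\Lambda_+)$. Since $\mi^F_*$ is onto gauge classes, there is $\hat b\in H^1(\LL_{q'};\Lambda_+)$ with
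\begin{equation}\label{gauge}
\mi^F_*\hat b\sim\check\mC_*\mi'_*\hat b' .
\end{equation}
Lemma \ref{potential} gives $w_i(\hat b)=w_i(\hat b')$. By the divisor axiom, this means
\begin{equation}\label{equal}
\theta_i^q(T^ve^{\hat b})=\theta_i^{q'}(e^{\hat b'})\qquad\text{for all }i\in I .
\end{equation}
Applying $\rho$ to \eqref{gauge} and using Lemma \ref{restriction}, we get
\[
\mi^F_*(\rho\hat b)\sim\check\mC_*\mi'_*b'\sim\mi^F_*\mC_*b'
\]
on $L_{q'}$. Hence $\rho\hat b=\mC_*b'$. By \eqref{transition}, the restriction of $T^ve^{\hat b}$ to $H_1(L_q)$ is the point $\psi(e^{b'})$.

So \eqref{equal} shows that $\psi^*\theta_i^q\cdot\theta_j^{q'}-\psi^*\theta_j^q\cdot\theta_i^{q'}$ vanishes on the polydisk $\exp H^1(L_{q'};\Lambda_+)$. By the identity theorem it vanishes on the chart. Thus the ratios of the theta series glue, and by \eqref{lead} they define a morphism.
\end{proof}

We put $\cL=\Theta^*\cO(1)$ and let $\theta_i\in H^0(X_0^\vee,\cL)$ be the pullbacks of the coordinates.

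\subsection{The mirror over an edge}
Let $V$, $V_\tau$ and $V_\sigma$ be the preimages under $\pi_0^\vee$ of $\Gamma$, $\Gamma_\tau$ and $q_\sigma$. They are compact analytic domains, and $V_\sigma=\Sp A_\sigma$ is an affinoid torus. For an affinoid algebra $A$, let $A^\circ$ be the unit ball of the supremum norm and let $\tilde A$ be its quotient by the elements of norm less than one.

For a face $\eta$, let $O_\eta\subset\PP_\Sigma$ be the open set where $u_j\neq0$ for all $j\in\eta$. The union $O$ of the $O_\tau$ over all ridges is the complement of the codimension-two strata.

\begin{prop}\label{edges}
The domain $V_\tau$ is a smooth connected affinoid $\Sp A_\tau$. The norm of an element of $A_\tau$ is the larger of its norms on $V_\sigma$ and $V_{\sigma'}$. If $\eta$ is a ridge or a facet and $i\in\eta$, then $\theta_j/\theta_i\in A_\eta^\circ$ for all $j\in I$, and there is an isomorphism
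\[
\tilde A_\eta\cong\cO(O_\eta),\qquad \theta_j/\theta_i\longmapsto u_j/u_i .
\]
\end{prop}

\begin{proof}
In the chart at $q$, put $y_{ji}=T^{E_j(q)-E_i(q)}Y^{\gamma_j-\gamma_i}$. Its valuation is the action coordinate $E_j-E_i$. By \eqref{small}, transition maps multiply $y_{ji}$ by the exponential of a function of norm less than one. By \eqref{lead} and \eqref{dominant}, for $i\in\sigma$ the function $\theta_j/\theta_i$ lies in $A_\sigma^\circ$. Its reduction is $\pm y_{ji}$ if $j\in\sigma$ and is $0$ otherwise. This proves the statement for facets.

Fix $i\in\tau$, and use the coordinates $x=y_{ai}$ and $y_j=y_{ji}$, $j\in\tau\setminus\{i\}$, along $\Gamma_\tau$. Divide $\Gamma_\tau$ into short segments, each contained in a chart. Lemma \ref{splitting} removes the gluing maps between consecutive segments, one at a time. We obtain
\[
V_\tau\cong\{0\le\val(x)\le\ell_\tau,\ \val(y_j)=0\}\subset(\Lambda^*)^n,
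\]
where the new coordinates differ from the old ones by factors $1+g$ with $\|g\|<1$.

Put $x'=T^{\ell_\tau}x^{-1}\prod y_j^{b_j}$. By \eqref{areas} it corresponds to $y_{a'i}$. The monomials $x^my^k$ ($m\ge0$) and $x'^my^k$ ($m>0$) form an orthonormal basis of $A_\tau$. Hence the norm is attained at one of the two ends, and
\[
\tilde A_\tau=\C[x,x',y_j^{\pm1}]/(xx')\ \hookrightarrow\ \tilde A_\sigma\times\tilde A_{\sigma'} .
\]
By \eqref{lead}, $\theta_j/\theta_i$ is analytic on $V_\tau$. Its norm and its reduction can be read off at the ends. The reduction is $\pm x$ for $j=a$, it is $\pm x'$ for $j=a'$, it is $\pm y_j$ for $j\in\tau\setminus\{i\}$, and it is $0$ for $j\notin\sigma\cup\sigma'$. Since $\tau$ lies in exactly the two facets $\sigma,\sigma'$, this is the required isomorphism.
\end{proof}

\subsection{The section ring}
For $s\in H^0(V,\cL^k)$, let $|s|_\sigma$ be the norm of $s/\theta_i^k$ on $V_\sigma$, for any $i\in\sigma$. It is independent of $i$ and multiplicative in $s$. By Proposition \ref{edges}, $\|s\|=\max_\sigma|s|_\sigma$ is a norm. Let $M_k$ be the set of $m\in\Z_{\ge0}^I$ of total degree $k$ whose support is a face of $\Sigma$.

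\begin{thm}\label{basis}
The monomials $\theta^m$, $m\in M_k$, form an orthonormal basis of $H^0(V,\cL^k)$. The restriction map $R_k=H^0(X_0^\vee,\cL^k)\to H^0(V,\cL^k)$ is bijective. The unit ball $R^\circ$ satisfies $R^\circ/\Lambda_+R^\circ\cong\C[\Sigma]$, and $R$ is a normal domain.
\end{thm}

\begin{proof}
Let $\|s\|\le1$. By Proposition \ref{edges}, $s/\theta_i^k\in A_\tau^\circ$ for every ridge $\tau$ and every $i\in\tau$. For distinct ridges, $O_\tau\cap O_{\tau'}$ is $O_\sigma$ if $\tau\cup\tau'$ is a facet $\sigma$, and is empty otherwise. The $V_\tau$ meet in the same pattern. So the reductions glue to a section $\bar s\in H^0(O,\cO(k))$, and $\bar s\neq0$ if $\|s\|=1$.

We claim that $H^0(O,\cO(k))=\C[\Sigma]_k$. On each component $\PP^n$ of $\PP_\Sigma$, a section is defined off a set of codimension two, so it is a homogeneous polynomial. Two facets that share a ridge containing the support of $m$ give the same coefficient of $u^m$. By (M1), any two facets containing a given face are joined by a chain of such ridges. This proves the claim.

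The reduction of $\theta^m$ is $u^m$, so the $\theta^m$, $m\in M_k$, are orthonormal. To see that they span, choose for each $m$ a facet $\sigma$ containing its support and an index $i\in\sigma$. Let $\lambda_m(s)$ be the coefficient of $\prod_jy_{ji}^{m_j}$ in the expansion of $s/\theta_i^k$ on $V_\sigma$. If $\|s\|\le1$, then $\lambda_m(s)$ lies in $\Lambda_0$ and reduces, up to sign, to the coefficient of $u^m$ in $\bar s$. So the matrix $(\lambda_m(\theta^{m'}))$ is invertible. Given any $s$, subtract a combination of the $\theta^m$ to make all $\lambda_m(s)$ vanish. If the remainder were nonzero, we could rescale it to norm one. Its reduction would be a nonzero element of $\C[\Sigma]_k$ with all coefficients zero, which is absurd.

The $\theta^m$ are defined on all of $X_0^\vee$, so restriction is onto. It is injective by the identity theorem, since $X_0^\vee$ is smooth and connected. The map $s\mapsto\bar s$ is multiplicative, which gives the description of $R^\circ/\Lambda_+R^\circ$.

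By the identity theorem again, $R$ embeds in the polynomial ring $A_\tau[\theta_i]$ for $i\in\tau$, so it is a domain. Its integral closure is nonnegatively graded. Let $g$ be an element of degree $k$ in this closure. Then $g/\theta_i^k$ lies in the fraction field of the regular domain $A_\tau$ and is integral over it, so it lies in $A_\tau$. These functions glue to a section over $V$. Hence $g\in R$.
\end{proof}

Thus $X^\vee=\Proj R$ is an irreducible normal subvariety of $\PP^{|I|-1}_\Lambda$, and $\Proj R^\circ$ is a flat model over $\Lambda_0$ with special fiber $\PP_\Sigma$. In particular $X^\vee$ has dimension $n$, and its degree $d$ is the number of facets. The morphism $\Theta$ factors through $(X^\vee)^\an$.

\subsection{Open immersion}

\begin{thm}\label{immersion}
The morphism $\Theta$ maps $V$ isomorphically onto the set of points of $(X^\vee)^\an$ that specialize into $O$. After shrinking $B_0$ around $\Gamma$, it is an open immersion on $X_0^\vee$.
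\end{thm}

\begin{proof}
The points that specialize into $O_\tau$ form the affinoid domain
\[
X^\vee_\tau=\{|\theta_j|\le|\theta_i|\ \text{ for all }j\in I,\ i\in\tau\}.
\]
Put $\theta_\tau=\prod_{i\in\tau}\theta_i$, and let $C_\tau$ be the degree zero part of $R^\circ[\theta_\tau^{-1}]$. The algebra of $X^\vee_\tau$ is obtained from $C_\tau$ by $T$-adic completion and inverting $T$. We show that the completion of $C_\tau\subset A_\tau^\circ$ is $A_\tau^\circ$.

First, $C_\tau[T^{-1}]\cap A_\tau^\circ=C_\tau$. Indeed, suppose $s\in R_{nk}$ and $s/\theta_\tau^k\in A_\tau^\circ$. Then $s\theta_\tau^N$ has norm at most one at the two facets containing $\tau$. At every other facet $\theta_\tau$ has norm less than one. So $s\theta_\tau^N\in R^\circ$ for large $N$, as required.

Second, $C_\tau$ is dense in $A_\tau^\circ$. By Proposition \ref{edges}, there is $\delta>0$ such that each of the topological generators $x,x',y_j^{\pm1}$ of $A_\tau^\circ$ lies in $C_\tau+T^\delta A_\tau^\circ$. Hence $A_\tau^\circ=C_\tau+T^\delta A_\tau^\circ$, and we iterate.

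So $\Theta:V_\tau\to X^\vee_\tau$ is an isomorphism. At a point over $q\in\Gamma$, the indices $j$ for which $|\theta_j|$ is largest are exactly the dominant ones, by \eqref{lead} and \eqref{dominant}. Therefore $V\cap\Theta^{-1}(X^\vee_\tau)=V_\tau$, and the first assertion follows.

Let $\xi\in V$. By what we have shown, $(X^\vee)^\an$ is smooth at $\Theta(\xi)$, the differential of $\Theta$ at $\xi$ is invertible, and $\xi$ and $\Theta(\xi)$ have the same completed residue field. The space $X_0^\vee$ is smooth and has no boundary, since $B_0$ is open. So $\Theta$ is \'etale at $\xi$, and it is a local isomorphism there by \cite[Theorem 3.4.1]{Be}. A local homeomorphism of Hausdorff spaces that is injective on a compact set is injective on a neighborhood of that set. Since $\pi_0^\vee$ is proper, this neighborhood of $V$ contains the preimage of a connected open neighborhood of $\Gamma$.
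\end{proof}

We shrink $B_0$ accordingly. Theorem \ref{basis} is not affected.

\subsection{Meromorphic functions}
The next argument is the classical dimension count along a curve with ample normal bundle; compare \cite{Ha}.

\begin{prop}\label{meromorphic}
Every meromorphic function on $X_0^\vee$ is rational on $X^\vee$.
\end{prop}

\begin{proof}
Let $C\subset X^\vee$ be cut out by $n-1$ general linear forms with complex coefficients. Their common zero set misses $\PP_\Sigma\setminus O$, which has dimension $n-2$. So $C^\an\subset V$ by Theorem \ref{immersion}. Forms with complex coefficients are Zariski dense among all linear forms. By Bertini's theorem, $C$ is therefore a smooth connected projective curve of degree $d$ with conormal bundle $\cO(-1)^{n-1}$.

Write a nonzero meromorphic function as $s/s'$, where $s,s'$ are sections of the line bundle $\mathcal M$ of its polar divisor. By GAGA, $\mathcal M|_C$ is algebraic. So there is a constant $c$ with $h^0(C,\mathcal M\otimes\cL^m)\le\max(0,dm+c)$ for all $m\in\Z$. Filter $H^0(X_0^\vee,\mathcal M\otimes\cL^k)$ by the order of vanishing along $C$. A nonzero section vanishes to finite order, by the identity theorem. Hence
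\[
h^0(X_0^\vee,\mathcal M\otimes\cL^k)\le\sum_{j\ge0}\binom{j+n-2}{n-2}\max\big(0,\,d(k-j)+c\big)=\frac{d\,k^n}{n!}+O(k^{n-1}).
\]
Each of the subspaces $sR_k$ and $s'R_k$ has dimension $dk^n/n!+O(k^{n-1})$. So they intersect nontrivially for large $k$, and $s/s'$ is a ratio of two elements of $R_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the model of Proposition \ref{models} and the fibration of \S\ref{affine}. Its fibers are graded, and their obstruction ideals vanish by Proposition \ref{unobstructed}. Proposition \ref{wall} gives $\cL$ and the $\theta_i$. Statement i) is Theorem \ref{basis}. Statement ii) follows from that theorem and Lemma \ref{SR}. Statement iii) is Theorem \ref{immersion}, and iv) is Proposition \ref{meromorphic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
Restrict a generator of the canonical sheaf of $X^\vee$ to $X_0^\vee$. In a chart it is a unit times $\bigwedge d\log Y_i$, and a unit of a polyhedral affinoid algebra has the form $cY^\alpha(1+g)$ with $\|g\|<1$. By \eqref{small}, the logarithmic Jacobians of the transition maps have norm one everywhere. So the valuations of these units glue to an affine function on $B_0$. Its minimum on $\Gamma$ is attained at a vertex. Its slopes along the edges at that vertex are nonnegative and sum to zero, so its differential vanishes there. As $B_0$ is connected, the function is constant. Thus $\alpha=0$ in every chart, and one rescaling gives $|c|=1$ in all of them.
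\end{proof}

\appendix
\section{Appendix}

\subsection{Existence of adapted models}\label{appmodels}
Similar models appear in \cite{BP,GSwall}. The extra point here is to keep the given polarization.

\begin{proof}[Proof of Proposition \ref{models}]
We work over a Zariski neighborhood of $0$ in the base. By semistable reduction and toroidal subdivision \cite{KKMS}, after a finite base change there is a projective semistable model $\cX'$ whose dual complex is simplicial. It is obtained from the closure of the family in a projective embedding by normalizations and by blowups in the central fiber. So $H$ extends to a relatively ample $\Q$-divisor on it. Add $\sum h_jD_j'$ to this divisor, where the $D'_j$ are the components of the central fiber and the $h_j$ are small real numbers that together with $1$ are linearly independent over $\Q$. Call the result $H'$.

Run the relative minimal model program with scaling of $H'$. A minimal model exists \cite[Theorem 1.1]{Fuj}, so the program terminates \cite[Theorem 4.1]{Bi}. It changes only the central fiber. We obtain a $\Q$-factorial model $\cX''$ whose central fiber $\sum_{i\in I}D_i$ is reduced and forms a dlt pair with $\cX''$. Moreover $K_{\cX''}\sim0$ near the central fiber, and so the transform $H''$ of $H'$ is relatively nef. Dividing a generator of the canonical sheaf by $t$ gives (M3).

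The program is an isomorphism at the generic point of every stratum of $\sum D_i$. So the dual complex $\Sigma$ of $\sum D_i$ is a subcomplex of that of $\cX'$, and it is simplicial. By \cite{NX}, it is the essential skeleton, it is homotopy equivalent to the dual complex of $\cX'$, and it is a closed pseudomanifold of dimension $n$. Its cohomology $H^n(\Sigma;\Q)$ is the weight zero part of the limit mixed Hodge structure on $H^n$, which is nonzero by maximality. So $\Sigma$ is orientable.

The links in $\Sigma$ are dual complexes of dlt log Calabi--Yau pairs. Such a complex is connected if it has positive dimension, and it has no rational cohomology in intermediate degrees \cite[Theorem 2 and \S2]{KX}. The links are therefore orientable pseudomanifolds with the rational homology of spheres. This proves (M1).

By \cite[Corollary 4.6]{NXY}, the model $\cX''$ is smooth with simple normal crossing central fiber along the one-dimensional strata. Each of these strata contains two zero-dimensional strata, so it is $\PP^1$ by adjunction. This proves (M2) on $\cX''$.

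By the base point free theorem \cite[Theorem 3.9.1]{BCHM}, $H''$ is the pullback of a relatively ample $\R$-divisor under a contraction $g:\cX''\to\mathcal Z$. This contraction is an isomorphism off the central fiber. If $g$ contracts a curve $C$, then $H''\cdot C=0$, and the independence of the $h_j$ gives $D_j\cdot C=0$ for all $j$. Suppose $C$ meets $Z_\tau$. Then $C$ meets every $D_i$ with $i\in\tau$, hence lies in all of them, and so $C=Z_\tau$. This contradicts $D_a\cdot Z_\tau=1$. Therefore $g$ is an isomorphism near $Z$.

Resolve $\mathcal Z$ by blowups over its singular locus, which lies in the central fiber and misses $Z$. The result has a relatively ample class that restricts to $c_1(H)$, and we may take it rational. Embed by this class, take the closure over the complete curve $S$, and resolve over the added points. Adding a large multiple of a fiber to the resulting relatively ample class gives the required K\"ahler class.
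\end{proof}

\subsection{Stanley--Reisner degenerations}
The following method is standard for mirror algebras; compare \cite{GHK,KWY,Po}.

\begin{lem}\label{SR}
Let $\Sigma$ satisfy (M1). Let $X^\vee\subset\PP_\Lambda^{|I|-1}$ be an irreducible normal variety whose closure over $\Lambda_0$ has special fiber $\PP_\Sigma$. Then $X^\vee$ is Gorenstein and log canonical, $h^p(X^\vee,\cO)=b_p(\Sigma)$, and the canonical sheaf of $X^\vee$ is trivial.
\end{lem}

\begin{proof}
The standard affine charts of $\PP_\Sigma$ are the spectra of the Stanley--Reisner rings of the vertex links. By (M1) they are Gorenstein \cite[\S5.6]{BrH}. Unions of coordinate subspaces are Du Bois, by Mayer--Vietoris. Hochster's formula gives $H^p(\PP_\Sigma,\cO)=H^p(\Sigma;\C)$ \cite[\S5.3]{BrH}. Since $\PP_\Sigma$ has normal crossings in codimension one, its dualizing sheaf restricts on each component to $\omega_{\PP^n}(n+1)\cong\cO$.

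The closure of $X^\vee$ defines a morphism from $\Spec\Lambda_0$ to the complex Hilbert scheme. Resolve the closure of its image, and lift the morphism by the valuative criterion. We obtain a flat projective family over a smooth irreducible complex variety. One closed fiber is $\PP_\Sigma$, and $X^\vee$ is a base change of the generic fiber.

Near the fiber $\PP_\Sigma$, the fibers are Gorenstein and Du Bois \cite{KoS}, and the numbers $h^p(\cO)$ are constant \cite{DJ}. A normal Gorenstein Du Bois variety is log canonical \cite{Ko}. By duality, $h^0(\omega_{X^\vee})=h^n(\cO_{X^\vee})=b_n(\Sigma)=1$. The degree of $\omega_{X^\vee}$ against $\cO(1)^{n-1}$ is zero, as on $\PP_\Sigma$. So a nonzero section of $\omega_{X^\vee}$ vanishes nowhere.
\end{proof}

\subsection{A splitting lemma}
We need a non-archimedean form of Cartan's lemma. For a compact interval $Q\subset\R$, let $A(Q)$ be the algebra of the affinoid $\{\val(y_1)\in Q,\ \val(y_2)=\dots=\val(y_n)=0\}$. Its norm is
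\[
\Big\|\sum c_\alpha y^\alpha\Big\|=\max_\alpha\ \max_{s\in Q}\ |c_\alpha|e^{-\alpha_1s}.
\]
For $g\in A(Q)^n$ with $\|g\|<1$, define $e_g(y^\alpha)=y^\alpha\exp\langle\alpha,g\rangle$. The exponential converges because the residue field has characteristic zero. We have $\|e_g(h)-h\|\le\|g\|\|h\|$, so $e_g$ is an isometric automorphism. These automorphisms form a group $G(Q)$, in which
\begin{equation}\label{product}
e_ge_h=e_{g+e_g(h)}=e_{g+h+k},\qquad\|k\|\le\|g\|\|h\|.
\end{equation}

\begin{lem}\label{splitting}
Let $s_0<s<s_1$. Every element of $G(\{s\})$ is a product $e_-e_+$ with $e_-\in G([s_0,s])$ and $e_+\in G([s,s_1])$. Consequently, gluing $\Sp A([s_0,s])$ to $\Sp A([s,s_1])$ by an element of $G(\{s\})$ gives $\Sp A([s_0,s_1])$, by an isomorphism that lies in $G$ on each piece.
\end{lem}

\begin{proof}
Write $g=g_-+g_+$, separating the terms with $\alpha_1<0$ from those with $\alpha_1\ge0$. Then $g_-$ converges over $[s_0,s]$ and $g_+$ converges over $[s,s_1]$, both with norm at most $\|g\|$. By \eqref{product}, $e_g=e_{g_-}e_{g'}e_{g_+}$ with $\|g'\|\le\|g\|^2$. Repeat this with $g'$. The products $e_-=e_{g_-}e_{g'_-}\cdots$ and $e_+=\cdots e_{g'_+}e_{g_+}$ converge, and $e_g=e_-e_+$. Changing coordinates on the two pieces by $e_-$ and $e_+$ makes the gluing map the identity.
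\end{proof}

\end{document}
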